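\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Tm}{T_{\max}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Lagrangian flow in positive K\"ahler--Einstein manifolds]{Finite-time singularities of Lagrangian mean curvature flow in positive K\"ahler--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lagrangian mean curvature flow in a compact K\"ahler--Einstein manifold of positive scalar curvature and complex dimension $n\ge2$, without symmetry or smallness assumptions. We prove that the flow becomes singular in finite time whenever the periods of the mean curvature form generate a nontrivial discrete group, with lifespan bounds of optimal order. This covers every rational non-monotone Lagrangian, and shows that singular initial data are $C^\infty$-dense whenever the first Betti number is positive. For monotone Lagrangians, long-time existence alone forces the Lagrangian angle to tend to zero uniformly and the flow to subconverge to the projection of a special Legendrian cycle. An embedded torus in $S^2\times S^2$ shows that this convergence need not be smooth.
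\end{abstract}

\maketitle

\section{Introduction}

We investigate the lifespan and the large time behaviour of smooth solutions to the mean curvature flow
\begin{equation}\label{flow}
\begin{cases}
\partial_tF=H, & x\in L,\ t>0,\\
F(\cdot,0)=F_0, & x\in L,
\end{cases}
\end{equation}
where $L$ is a closed connected $n$-manifold, $F_0:L\to M$ is a Lagrangian immersion, and $H$ is the mean curvature vector of $F_t=F(\cdot,t)$. Throughout, $(M,g,J)$ is a compact connected K\"ahler manifold of complex dimension $n\ge2$, with K\"ahler form $\omega=g(J\cdot,\cdot)$, such that
\[
\operatorname{Ric}=\kappa g\qquad\text{for some }\kappa>0 .
\]
We write $\Tm\in(0,\infty]$ for the maximal existence time and $V(t)$ for the volume of $F_t$. The flow is called \emph{immortal} if $\Tm=\infty$.

Smoczyk \cite{Smo} showed that \eqref{flow} preserves the Lagrangian condition, which makes it a natural tool for finding minimal Lagrangians. The basic obstruction is carried by the closed \emph{mean curvature form} $\alpha_t=g(J\,dF_t(\cdot),H)$. By Cieliebak and Goldstein \cite{CG}, a disc $D$ with boundary on $F_t$ and Maslov index $m(D)$ satisfies
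\begin{equation}\label{CG}
\int_{\partial D}\alpha_t=\pi\, m(D)-\kappa\,\omega(D).
\end{equation}
Since $M$ is simply connected \cite{Kob}, every loop bounds such a disc. Thus the \emph{period group}
\[
\Gamma:=\Big\{\int_\gamma\alpha_0 \;\Big|\; \gamma\in H_1(L;\Z)\Big\}\subset\R
\]
is trivial exactly when $F_0$ is \emph{monotone}. The group $\Gamma$ is discrete whenever $F_0$ is \emph{rational}, meaning that the areas $\omega(D)$ form a discrete group. Indeed, these areas include nonzero elements of $2\pi\kappa^{-1}\Z$ coming from spheres, so that $\kappa\,\omega(D)\in\frac{2\pi}{k}\Z$ for a fixed integer $k$.

The behaviour of \eqref{flow} for $\kappa>0$ is understood in several special situations.
\begin{itemize}
\item In the one-dimensional model, an embedded curve on the round sphere converges to a great circle if it is monotone, that is, if it bisects the area. Otherwise it shrinks to a point in finite time \cite{Gage,Gray}.
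\item A monotone Lagrangian flows to a minimal one if its first Laplace eigenvalue exceeds $\kappa$ and its mean curvature is sufficiently small in $L^2$ \cite{Li}. Convergence is also known for graphs of area preserving diffeomorphisms of $S^2$ \cite{Wang} and of pinched symplectomorphisms of $\mathbb{CP}^n$ \cite{MW}.
\item Under symmetry assumptions, Pacini \cite{Pac} described the flow of Lagrangian orbits through the moment map, and Evans \cite{Eva} flowed circle-invariant monotone tori in $\mathbb{CP}^2$, with surgeries, to a Clifford torus. Recently, Fujihara, Kajigaya and Wood \cite{FKW} proved a convergence theorem for flows of cohomogeneity one.
\end{itemize}

In Calabi--Yau manifolds, the relation between long-time existence and convergence is at the centre of the conjectures of Thomas and Yau \cite{TY} and Joyce \cite{Joy}. There Neves \cite{Nev13} constructed finite-time singularities in every Hamiltonian isotopy class of embedded surfaces, while Su, Tsai and Wood \cite{STW} constructed singularities that form only at infinite time. The theorem of Chen and He \cite{CH}, which excludes the latter, requires volume growth of the ambient manifold.

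For $\kappa>0$ one has $[\alpha_t]=e^{\kappa t}[\alpha_0]$, so a non-monotone flow cannot converge smoothly. This shows only that it degenerates in finite \emph{or infinite} time, because nothing prevents the induced metrics from collapsing as $t\to\infty$. For the same reason, it is not clear what long-time existence implies in the monotone case. To our knowledge, neither question has been answered for general initial data in any dimension $n\geq2$. We answer the first for all rational Lagrangians and the second for all monotone ones.

\subsection*{Main ideas and results}

Locally $\alpha_t=du$, where the angle $u$ satisfies
\[
\partial_tu=\Delta u+\kappa u\qquad\text{and}\qquad|\nabla u|=|H|.
\]
We consider a weighted volume $\F$ of the part of the Lagrangian on which $u$ lies in a window that shrinks slowly over a time interval of length $\tau$. If the window is wide enough, the loss of volume compensates for the concavity of the weight, and
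\[
\frac{d}{dt}\F+\D\le0
\]
holds with a nonnegative dissipation rate $\D$. The central estimate is the functional inequality
\begin{equation}\label{introFD}
c_1\big(\tau^{-n/2}\F\big)^{1-\delta}\le\tau^{-n/2}(\F+\tau\D),
\qquad \delta:=\frac1{3n-2},
\end{equation}
where $c_1>0$ depends only on $M$. It implies that a window of small volume becomes empty within time $\tau$. On the other hand, the periods grow like $e^{\kappa t}$ while the total volume decreases. Hence some window eventually has small volume, although by connectedness no window can be empty.

This leads to our main result.

\begin{theorem}\label{thm:sing}
There is a constant $C_0>0$, depending only on $(M,g)$, with the following property. Let $F_0$ be a Lagrangian immersion with $\Gamma=p\Z$ for some $p>0$, and put $x:=C_0V(0)/p$. Then
\[
\Tm\le
\begin{cases}
x^{2/n}, & \text{if } x<1,\\
1+\kappa^{-1}\log x, & \text{if } x\ge1.
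\end{cases}
\]
In particular, every rational non-monotone Lagrangian develops a singularity in finite time.
\end{theorem}

Both bounds have the optimal order; see the end of Section~\ref{sec:sing}. The theorem does not cover dense period groups, and we do not know whether the flow can be immortal in that case. Discrete period groups are nevertheless abundant.

\begin{corollary}\label{cor:dense}
If $b_1(L)\ge1$, then the initial data with $\Tm<\infty$ are $C^\infty$-dense among the Lagrangian immersions of $L$. If $b_1(L)=1$, then $\Tm<\infty$ for every non-monotone Lagrangian immersion of $L$.
\end{corollary}

This is false for $\kappa<0$, where all small Lagrangian perturbations of a minimal Lagrangian have convergent flows \cite{Li}.

To describe the monotone case, let $\pr:\mathcal S\to M$ be the unit circle bundle of the canonical bundle of $M$. Its fibres consist of the forms $dz_1\wedge\dots\wedge dz_n$ associated with unitary coframes. We give $\mathcal S$ the connection induced by $g$ and the associated submersion metric, and we denote by $\Psi$ the tautological $n$-form, $\Psi_\xi=\xi\circ d\pr$. The form $\re\Psi$ has comass one, and it equals one only on horizontal planes with Lagrangian projection \cite{HL}. A \emph{special Legendrian cycle} is an integral $n$-current $Z$ in $\mathcal S$ without boundary whose mass equals $Z(\re\Psi)$.

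\begin{theorem}\label{thm:conv}
Let $F_0$ be monotone with $\Tm=\infty$, and put $V_\infty:=\lim_{t\to\infty}V(t)$. Then $V_\infty>0$, and the following hold.
\begin{enumerate}
\item[(i)] There is a solution $\theta$ of $\partial_t\theta=\Delta\theta+\kappa\theta$ with $d\theta=\alpha_t$ such that
\[
\|\theta(\cdot,t+1)\|_{L^\infty(L)}^2\le C\big(1+V(0)^2\big)\big(V(t)-V_\infty\big)\qquad\text{for all }t\ge1,
\]
where $C$ depends only on $(M,g)$. In particular, $\theta\to0$ uniformly.
\item[(ii)] Let $L$ be oriented. Every sequence of times tending to infinity has a subsequence $(t_j)$ along which $F_{t_j}$ converges, as a varifold, to the projection of a special Legendrian cycle $Z$ of mass $V_\infty$. The limit is a stationary Lagrangian integral varifold, and $F_{t_j}(L)$ converges to its support in the Hausdorff distance. Outside a closed set of Hausdorff dimension at most $n-2$, the support of $Z$ is smooth and projects to an immersed minimal Lagrangian.
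\end{enumerate}
\end{theorem}

If $L$ is not orientable, then (ii) applies to its orientation cover. The mode of convergence cannot be improved to smooth convergence.

\begin{theorem}\label{thm:ex}
For every $n\ge2$, the product of $n$ unit two-spheres contains an embedded monotone Lagrangian torus whose flow is immortal and whose second fundamental form $A$ satisfies $\limsup_{t\to\infty}\|A(\cdot,t)\|_{L^\infty}=\infty$.
\end{theorem}

Thus $\kappa>0$ alone does not rule out infinite-time singularities (compare \cite[Proposition~2.1]{Eva}). In particular, Theorems~\ref{thm:sing} and~\ref{thm:conv} cannot be derived from a general curvature bound for immortal flows.

\begin{remark}
Forcing a finite lifespan by comparing a Lyapunov functional with a power of its dissipation rate is the strategy of Winkler \cite{Win} for the Keller--Segel system. Shrinking cut-offs that lead to finite-time extinction belong to the local energy method \cite{ADS}. Functions of the Lagrangian angle were used as weights for the volume by Neves \cite{Nev07}. The new point here is a compactly supported weight in the angle variable for which \eqref{introFD} holds, with no control of the curvature or the topology of $L$. The reduction to a flow of curves in Section~\ref{sec:ex}, with minimal necks as barriers, follows the approach to equivariant flows in \cite{Nev07,Eva}.
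\end{remark}

Section~\ref{sec:prel} collects the evolution equations and two classical inequalities. Section~\ref{sec:FD} establishes \eqref{introFD}. Theorem~\ref{thm:sing} and Corollary~\ref{cor:dense} are proved in Section~\ref{sec:sing}, Theorem~\ref{thm:conv} in Section~\ref{sec:conv}, and Theorem~\ref{thm:ex} in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prel}

Gradients, Laplacians and the measure $\mu_t$ always refer to the metric induced by $F_t$. We first recall the basic properties of the flow; see \cite{Smo} and \cite[Section~2]{Li}.

\begin{proposition}
The immersions $F_t$ are Lagrangian for all $t\in[0,\Tm)$. The forms $\alpha_t$ are closed and satisfy $|\alpha_t|=|H|$, and
\begin{equation}\label{evol}
\partial_t\alpha_t=d(\dv\alpha_t)+\kappa\alpha_t,
\qquad
\partial_t\,d\mu_t=-|H|^2\,d\mu_t .
\end{equation}
\end{proposition}

When $\Gamma$ is discrete, the mean curvature form has a proper caloric potential. If $\Gamma=\{0\}$, let $\widehat L:=L$. If $\Gamma=p\Z$ with $p>0$, let $\widehat L\to L$ be the infinite cyclic covering defined by the kernel of the period homomorphism. All quantities are pulled back to $\widehat L$ without change of notation.

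\begin{lemma}\label{lem:phi}
If $\Gamma$ is discrete, then there is a smooth function $\phi$ on $\widehat L\times[0,\Tm)$ with
\[
\partial_t\phi=\Delta\phi\qquad\text{and}\qquad d\phi=e^{-\kappa t}\alpha_t .
\]
If $\Gamma=p\Z$ with $p>0$, then a generator of the deck group shifts $\phi$ by $p$. In that case $\phi(\cdot,t)$ maps onto $\R$, and $\phi$ is proper on $\widehat L\times[0,t]$, for every $t<\Tm$.
\end{lemma}

\begin{proof}
Let $\phi_0$ be a primitive of $\alpha_0$ on $\widehat L$, and define
\[
\phi(\cdot,t):=\phi_0+\int_0^te^{-\kappa s}\dv\alpha_s\,ds .
\]
By \eqref{evol}, $d\phi=\alpha_0+\int_0^t\partial_s(e^{-\kappa s}\alpha_s)\,ds=e^{-\kappa t}\alpha_t$. Hence $\partial_t\phi=e^{-\kappa t}\dv\alpha_t=\Delta\phi$. The remaining claims hold because $\phi-\phi_0$ descends to the compact manifold $L$ and $\widehat L$ is connected.
\end{proof}

Fix an isometric embedding $M\subset\R^N$. The Euclidean mean curvature vector of $F_t$ is $H+W$, where $W$ is a partial trace of the second fundamental form of $M$. Thus $|W|\le\Lambda$ for a constant $\Lambda$ depending only on $M$. The Sobolev inequality of Michael and Simon \cite{MS} gives a constant $C_S$, depending only on $M$, such that
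\begin{equation}\label{MS}
\Big(\int_{\widehat L}f^{\frac n{n-1}}\,d\mu_t\Big)^{\frac{n-1}n}
\le C_S\int_{\widehat L}\big(|\nabla f|+(|H|+\Lambda)f\big)\,d\mu_t
\end{equation}
for all nonnegative $f\in C^1_c(\widehat L)$. We also need a standard consequence of Huisken's monotonicity formula \cite{Hui}.

\begin{lemma}\label{lem:mv}
Let $0\le s<t<\Tm$, and let $w\ge0$ be a smooth function on $L\times[s,t]$ with $\partial_tw\le\Delta w$. Then for all $x\in L$,
\[
w(x,t)\le\frac{e^{\Lambda^2(t-s)/4}}{(4\pi(t-s))^{n/2}}
\int_Lw(y,s)\exp\Big(-\frac{|F(y,s)-F(x,t)|^2}{4(t-s)}\Big)\,d\mu_s(y).
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the $n$-dimensional backward heat kernel on $\R^N$ centred at $(F(x,t),t)$, and let $Y$ be the normal part of $D\log\rho$. Huisken's computation, for the velocity $H$ and the mean curvature $H+W$, gives
\[
\frac{d}{dt'}\int_Lw\rho\,d\mu_{t'}
\le-\int_Lw\rho\,\langle Y-H,Y-H-W\rangle\,d\mu_{t'}
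\le\frac{\Lambda^2}4\int_Lw\rho\,d\mu_{t'} .
\]
It remains to integrate and to note that $\lim_{t'\nearrow t}\int_Lw\rho\,d\mu_{t'}\ge w(x,t)$.
\end{proof}

\section{Localized volume controlled by its dissipation rate}\label{sec:FD}

In this section we construct $\F$ and $\D$ and prove \eqref{introFD}. Suppose that $\Gamma$ is discrete, and fix
\begin{equation}\label{par}
c\in\R,\qquad \tau\in(0,1],\qquad s\ge0\qquad\text{with } s+\tau<\Tm .
\end{equation}
For $t\in[s,s+\tau]$ we define
\[
b(t):=8-\frac{4(t-s)}\tau\in[4,8],\qquad
z:=\frac{e^{\kappa t}(\phi-c)}{b(t)},\qquad
\zeta:=(1-z^2)_+ .
\]
By Lemma~\ref{lem:phi}, $\zeta$ has compact support in $\widehat L\times[s,s+\tau]$, and
\begin{equation}\label{zeq}
\partial_tz=\Delta z+\Big(\kappa+\frac4{\tau b}\Big)z,
\qquad|\nabla z|=\frac{|H|}b .
\end{equation}
The localized volume and its dissipation rate are
\[
\F(t):=\int_{\widehat L}\zeta^3\,d\mu_t,
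\qquad
\D(t):=\frac18\int_{\widehat L}\zeta|H|^2\,d\mu_t+\frac3\tau\int_{\widehat L}z^2\zeta^2\,d\mu_t .
\]
The lower bound $b\ge4$ on the width of the window makes $\F$ a Lyapunov functional.

\begin{lemma}\label{lem:diss}
We have $\F'+\D\le0$ on $[s,s+\tau]$.
\end{lemma}

\begin{proof}
The function $\eta(z):=(1-z^2)_+^3$ is of class $C^2$, with
\[
z\eta'(z)=-6z^2\zeta^2\qquad\text{and}\qquad\eta''(z)=6\zeta(4-5\zeta).
\]
Using \eqref{evol} and \eqref{zeq} and integrating by parts, we obtain
\[
\F'=-\int_{\widehat L}\Big(\eta+\frac{\eta''}{b^2}\Big)|H|^2\,d\mu_t
-6\Big(\kappa+\frac4{\tau b}\Big)\int_{\widehat L}z^2\zeta^2\,d\mu_t .
\]
Since $4\le b\le8$, we have $\kappa+\frac4{\tau b}\ge\frac1{2\tau}$ and
\[
\eta+\frac{\eta''}{b^2}=\frac\zeta{b^2}\big(b^2\zeta^2-30\zeta+24\big)
\ge\frac\zeta{64}\big(16\zeta^2-30\zeta+24\big)\ge\frac\zeta8 .
\]
Here we used that the last polynomial is at least $24-\frac{225}{16}>8$.
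\end{proof}

The second term of $\D$, which comes from the shrinking of the window, controls a lower power of $\zeta$ than $\F$ does. This gain lets the Sobolev inequality close.

\begin{lemma}\label{lem:FD}
There is $c_1>0$, depending only on $(M,g)$, such that \eqref{introFD} holds on $[s,s+\tau]$.
\end{lemma}

\begin{proof}
Abbreviate $E:=\F+\tau\D$. Since $\zeta^2=\zeta^3+z^2\zeta^2$,
\begin{equation}\label{twobounds}
\int_{\widehat L}\zeta^2\,d\mu_t\le E
\qquad\text{and}\qquad
\int_{\widehat L}\zeta|H|^2\,d\mu_t\le\frac{8E}\tau .
\end{equation}
The function $f:=\zeta^{5/2}$ satisfies $|\nabla f|\le\frac54\zeta^{3/2}|H|$ by \eqref{zeq}. The Cauchy--Schwarz inequality, \eqref{twobounds} and $\tau\le1$ therefore yield
\[
\int_{\widehat L}\big(|\nabla f|+(|H|+\Lambda)f\big)\,d\mu_t
\le\frac94\int_{\widehat L}\zeta^{3/2}|H|\,d\mu_t+\Lambda E
\le(7+\Lambda)\,\tau^{-1/2}E .
\]
Put $r:=\frac{5n}{2(n-1)}$. By \eqref{MS},
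\begin{equation}\label{highpower}
\tau^{-n/2}\int_{\widehat L}\zeta^r\,d\mu_t\le C_1\big(\tau^{-n/2}E\big)^{\frac n{n-1}},
\qquad C_1:=\big(C_S(7+\Lambda)\big)^{\frac n{n-1}} .
\end{equation}
As $r\le5$ and $0\le\zeta\le1$, we have $\zeta^3\le\zeta^{4/3}\zeta^{r/3}$. H\"older's inequality, \eqref{twobounds} and \eqref{highpower} now give
\[
\tau^{-n/2}\F
\le\Big(\tau^{-n/2}\int_{\widehat L}\zeta^2\,d\mu_t\Big)^{2/3}
\Big(\tau^{-n/2}\int_{\widehat L}\zeta^r\,d\mu_t\Big)^{1/3}
\le C_1^{1/3}\big(\tau^{-n/2}E\big)^{\frac23+\frac n{3(n-1)}} .
\]
The last exponent equals $\frac{3n-2}{3n-3}=\frac1{1-\delta}$, so the claim holds with $c_1:=C_1^{-(1-\delta)/3}$.
\end{proof}

Together, the two lemmas show that each value taken by $\phi$ is backed by a definite amount of volume at earlier times.

\begin{lemma}\label{lem:clear}
There is $\varepsilon_0>0$, depending only on $(M,g)$, such that the following holds. If $c,\tau,s$ satisfy \eqref{par} and $\phi(\cdot,s+\tau)$ takes the value $c$, then
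\[
\mu_s\big(\{x\in\widehat L\mid|\phi(x,s)-c|<8e^{-\kappa s}\}\big)>\varepsilon_0\tau^{n/2}.
\]
\end{lemma}

\begin{proof}
Define $\varepsilon_0$ by $\varepsilon_0^\delta=c_1\delta/2$, and let $y:=\tau^{-n/2}\F$. If the assertion fails, then $y(s)\le\varepsilon_0$. Since $y$ is nonincreasing, $y^\delta\le c_1/2$ on $[s,s+\tau]$. Lemmas~\ref{lem:diss} and~\ref{lem:FD} then imply
\[
\tau y'\le y-c_1y^{1-\delta}\le-\frac{c_1}2\,y^{1-\delta}.
\]
Thus $(y^\delta)'\le-\varepsilon_0^\delta/\tau$ as long as $y>0$, which forces $y(s+\tau)=0$. This is impossible, because $\zeta(\cdot,s+\tau)$ is continuous and equals $1$ at some point.
\end{proof}

\section{Finite-time singularities forced by nonzero periods}\label{sec:sing}

We now integrate Lemma~\ref{lem:clear} over all levels. The resulting estimate treats the monotone and the non-monotone case at once. Let
\[
\ell(t):=
\begin{cases}
p, & \text{if }\Gamma=p\Z\text{ with }p>0,\\
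\max_L\phi(\cdot,t)-\min_L\phi(\cdot,t), & \text{if }\Gamma=\{0\}.
\end{cases}
\]

\begin{lemma}\label{lem:osc}
Let $\Gamma$ be discrete and $C_0:=16/\varepsilon_0$. Then
\[
e^{\kappa s}\,\ell(s+\tau)\le C_0\,\tau^{-n/2}\,V(s)
\]
for all $\tau\in(0,1]$ and $s\ge0$ with $s+\tau<\Tm$.
\end{lemma}

\begin{proof}
Let $I:=[0,p)$ if $\Gamma=p\Z$ with $p>0$, and $I:=\phi(L,s+\tau)$ if $\Gamma=\{0\}$. In both cases $I$ is an interval of length $\ell(s+\tau)$, and Lemma~\ref{lem:clear} applies to every $c\in I$. With $w:=8e^{-\kappa s}$, it therefore suffices to show that
\[
\int_I\mu_s\big(\{|\phi(\cdot,s)-c|<w\}\big)\,dc\le2wV(s).
\]
If $\Gamma=\{0\}$, this is Fubini's theorem. Otherwise, let $U\subset\widehat L$ be a measurable fundamental domain. The left-hand side then equals
\[
\int_U\sum_{k\in\Z}\big|\{c\in[0,p)\mid|\phi(x,s)+kp-c|<w\}\big|\,d\mu_s(x)=2w\,\mu_s(U)=2wV(s).\qedhere
\]
\end{proof}

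\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Since $V$ is nonincreasing, Lemma~\ref{lem:osc} gives
\[
e^{\kappa s}\tau^{n/2}\le x\qquad\text{whenever }\tau\in(0,1],\ s\ge0,\ s+\tau<\Tm .
\]
If $x<1$, the choice $s=0$ shows that $\min\{1,\Tm\}\le x^{2/n}<1$, and hence $\Tm\le x^{2/n}$. If $x\ge1$ and $\Tm>1$, the choice $\tau=1$ shows that $s\le\kappa^{-1}\log x$ for all $s\in[0,\Tm-1)$. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
By Weinstein's neighbourhood theorem, $F_0$ extends to a symplectic immersion $\Phi$ of a neighbourhood of the zero section of $T^*L$. For every small closed one-form $\beta$, the map $\Phi\circ\beta$ is a Lagrangian immersion. This deformation preserves Maslov indices and changes the area of a disc by $\pm\int_{\partial D}\beta$, with a sign fixed by convention. By \eqref{CG}, the mean curvature form of $\Phi\circ\beta$ has the class $[\alpha_0]\mp\kappa[\beta]$.

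If $b_1(L)\ge1$, there are harmonic forms $\beta$, arbitrarily small in $C^\infty$, for which this class is a nonzero element of $H^1(L;\mathbb Q)$. Its period group is then nontrivial and discrete, and Theorem~\ref{thm:sing} applies. If $b_1(L)=1$, every nonzero class has a nontrivial discrete period group.
\end{proof}

\begin{remark}
Let $M$ be the product of $n$ unit spheres, so that $\kappa=1$, and let $F_0$ be the product of $n$ latitude circles of height $h\in(0,1)$. The height at time $t$ is $he^t$, and
\[
\Tm=\log\frac1h,\qquad p=2\pi h,\qquad V(0)=(2\pi)^n(1-h^2)^{n/2}.
\]
Thus $\Tm=\log x+O(1)$ as $h\to0$, while $\Tm$ is comparable to $x^{2/n}$ as $h\to1$.
\end{remark}

\section{Convergence of immortal monotone flows}\label{sec:conv}

In this section $\Gamma=\{0\}$ and $\Tm=\infty$. The equation for the angle has exponentially growing solutions, and Lemma~\ref{lem:osc} shows that an immortal flow must avoid them.

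\begin{lemma}\label{lem:theta}
After adding a constant to $\phi$, the function $\theta:=e^{\kappa t}\phi$ has the properties in Theorem~\ref{thm:conv}{\rm(i)}. Moreover, $V_\infty>0$.
\end{lemma}

\begin{proof}
By the maximum principle, the compact intervals $\phi(L,t)$ are nested. We normalize $\phi$ so that they all contain $0$. Lemma~\ref{lem:osc} with $\tau=1$ then gives
\[
|\theta|\le e^{\kappa t}\ell(t)\le K:=e^\kappa C_0V(0)\qquad\text{for all }t\ge1 .
\]
Clearly $d\theta=\alpha_t$ and $\partial_t\theta=\Delta\theta+\kappa\theta$. Hence $X(t):=\int_L\theta^2\,d\mu_t$ satisfies
\[
X'=2\kappa X-\int_L(2+\theta^2)|H|^2\,d\mu_t .
\]
As $X$ is bounded, we can integrate from infinity. Using $V'=-\int_L|H|^2\,d\mu_t$, we obtain for $t\ge1$
\[
X(t)=\int_t^\infty e^{2\kappa(t-s)}\int_L(2+\theta^2)|H|^2\,d\mu_s\,ds
\le(2+K^2)\big(V(t)-V_\infty\big).
\]
Lemma~\ref{lem:mv} with $w=\phi^2$ yields $\theta(x,t+1)^2\le e^{2\kappa+\Lambda^2/4}X(t)$ for all $x\in L$, which proves the estimate. The same lemma with $w=1$ gives $V(t)\ge e^{-\Lambda^2/4}$ for all $t$.
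\end{proof}

In $M$, different sheets of $F_t$ may cancel as currents. The next lemma shows that this does not happen after lifting to $\mathcal S$.

\begin{lemma}\label{lem:lift}
Let $L$ be oriented. Then there are horizontal isometric immersions $G_t:L\to\mathcal S$ with $\pr\circ G_t=F_t$ and $G_t^*\Psi=e^{i\theta}d\mu_t$. Every sequence of times tending to infinity has a subsequence along which $G_t$ converges, both as a current and as a varifold, to a special Legendrian cycle $Z$ of mass $V_\infty$.
\end{lemma}

\begin{proof}
Let $\sigma_t$ be the section of $F_t^*\mathcal S$ with $\sigma_t(e_1,\dots,e_n)=1$ for every oriented orthonormal frame of $L$. Since the cubic form $g(A(\cdot,\cdot),J\cdot)$ is symmetric,
\[
(\nabla_Y\sigma_t)(e_1,\dots,e_n)=-i\sum_kg\big(A(Y,e_k),Je_k\big)=-i\alpha_t(Y).
\]
Hence $G_t:=e^{i\theta}\sigma_t$ is parallel, and it has the stated properties.

The integral cycles $(G_t)_\#[L]$ have mass at most $V(t)$. By the Federer--Fleming compactness theorem \cite{Sim}, a subsequence converges to an integral cycle $Z$. Lower semicontinuity of the mass $\mathbf M$ and Lemma~\ref{lem:theta} give
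\[
\mathbf M(Z)\le V_\infty=\lim_{t\to\infty}\int_L\cos\theta\,d\mu_t=Z(\re\Psi)\le\mathbf M(Z).
\]
So $Z$ is special Legendrian and has mass $V_\infty$.

Along a further subsequence, the oriented varifolds of $G_t$ converge to a measure $\mathcal W$ of total mass $V_\infty$ on the bundle of unit simple $n$-vectors. Disintegrate $\mathcal W$ into probability measures $\mathcal W_y$ on the fibres and a measure $\|\mathcal W\|$ on $\mathcal S$. Then
\[
\vec Z\,\|Z\|=\Big(\int\xi\,d\mathcal W_y(\xi)\Big)\|\mathcal W\| .
\]
Since $\|Z\|$ and $\|\mathcal W\|$ have the same total mass, the barycentre in parentheses has norm one almost everywhere. By strict convexity of the Euclidean norm, $\mathcal W_y$ is the Dirac mass at $\vec Z(y)$, and $\|\mathcal W\|=\|Z\|$. This is the claimed varifold convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
In view of Lemma~\ref{lem:theta}, only (ii) remains. Take $(t_j)$ and $Z$ from Lemma~\ref{lem:lift}. The projection $\pr$ is isometric on horizontal planes, so $F_{t_j}$ converges to the push-forward $\mathcal V$ of the varifold of $Z$. This is an integral varifold with Lagrangian tangent planes.

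Given a smooth vector field $X$ on $M$, put $Y:=\cos\theta\,X+\sin\theta\,JX$ along $F_t$. Since $H=J\nabla\theta$,
\[
\dv_LY=\cos\theta\,\dv_LX+\sin\theta\,\dv_L(JX)-g(H,Y).
\]
The first variation formula $\int_L\dv_LY\,d\mu_t=-\int_Lg(H,Y)\,d\mu_t$ therefore reads
\[
\int_L\big(\cos\theta\,\dv_LX+\sin\theta\,\dv_L(JX)\big)\,d\mu_t=0 .
\]
As $\theta\to0$ uniformly, $\mathcal V$ is stationary.

Next, $\int_{t_j-1}^{t_j}\int_L(|H|+|H|^2)\,d\mu_t\,dt\to0$. Hence for each $r\in(0,1]$, the images of the measures $\mu_{t_j-r}$ in $M$ also converge to $\|\mathcal V\|$. If $y_0$ is a limit of points of $F_{t_j}(L)$ along a subsequence, then Lemma~\ref{lem:mv} with $w=1$ implies
\[
1\le\frac{e^{\Lambda^2r/4}}{(4\pi r)^{n/2}}\int_Me^{-|y-y_0|^2/(4r)}\,d\|\mathcal V\|(y)
\qquad\text{for all }r\in(0,1].
\]
Letting $r\to0$ shows that $y_0$ lies in the support of $\|\mathcal V\|$. Conversely, every point of this support is a limit of points of $F_{t_j}(L)$, by weak convergence. This proves Hausdorff convergence.

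Finally, Spolaor \cite{Spo} proved that an $n$-dimensional integral cycle which is semicalibrated by a smooth form of comass one is regular outside a closed set of Hausdorff dimension at most $n-2$. This applies to $Z$ and $\re\Psi$. On the regular part, $Z$ is horizontal and $\Psi$ restricts to the volume form. The section $\sigma$ of its Lagrangian projection is therefore parallel, so the projection is minimal.
\end{proof}

\section{Initial data with an infinite-time singularity}\label{sec:ex}

It remains to construct the torus in Theorem~\ref{thm:ex}. Taking products with equators, we may assume that $M=S^2\times S^2$. We use heights $h_k$ and longitudes $\varphi_k$ on the two factors, with $\omega=\sum_kdh_k\wedge d\varphi_k$.

Let $\Sigma:=(-1,1)\times\R$ have coordinates $(h,\psi)$, and put $q:=1-h^2$. Define $\iota:\Sigma\times(\R/2\pi\Z)\to M$ by
\[
h_1=h_2=h,\qquad\varphi_1=\frac\psi2+\chi,\qquad\varphi_2=\frac\psi2-\chi .
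\]
Then
\[
\iota^*\omega=dh\wedge d\psi,\qquad
\iota^*g=g_\Sigma+2q\,d\chi^2,\qquad
g_\Sigma:=\frac2q\,dh^2+\frac q2\,d\psi^2 .
\]
Thus every closed immersed curve $\gamma$ in $\Sigma$ defines a Lagrangian torus $\iota(\gamma,\chi)$. A prime will denote the derivative with respect to the $g_\Sigma$-arclength $l$. We write $\nu$ for the left unit normal and define the tangent angle $\beta$ and a function $\lambda$ by
\[
h'=\sqrt{q/2}\,\cos\beta,\qquad\psi'=\sqrt{2/q}\,\sin\beta,\qquad\lambda:=-\frac h{\sqrt{2q}} .
\]

\begin{lemma}\label{lem:red}
The tori solve \eqref{flow} if the curves solve
\begin{equation}\label{curve}
\partial_t\gamma=v\nu,\qquad v:=\beta'-h\psi' .
\end{equation}
In that case $\alpha_t=d\beta-h\,d\psi$, and with $\Delta$ denoting the Laplacian of the torus,
\begin{equation}\label{hbeta}
(\partial_t-\Delta)h=h,\qquad
(\partial_t-\Delta)\beta=-\frac{1+h^2}q\sin\beta\cos\beta,\qquad
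(q\sin\beta)'=qv\cos\beta .
\end{equation}
\end{lemma}

\begin{proof}
For each point of the torus, the exchange of the two factors followed by a suitable shift of $\chi$ fixes that point. It also preserves the torus and reverses the normal of the hypersurface $\{h_1=h_2\}$. Hence $H$ is a multiple of $\nu$. The geodesic curvature of $\gamma$ is $\beta'+\lambda\sin\beta$, and the $\chi$-circles have normal curvature $-\partial_\nu\log\sqrt q=\lambda\sin\beta$. Their sum is $\beta'+2\lambda\sin\beta=v$, which proves the first two claims.

Under \eqref{curve},
\[
\partial_th=-\sqrt{q/2}\;v\sin\beta,\qquad\partial_t\beta=v'-\lambda v\cos\beta .
\]
For functions $w$ independent of $\chi$ we have $\Delta w=w''+\lambda\cos\beta\,w'$. Inserting $v=\beta'+2\lambda\sin\beta$ and $\lambda'=-\cos\beta/(2q)$ gives \eqref{hbeta}.
\end{proof}

In the conformal metric $\tilde g:=q\,g_\Sigma$, the velocity $v\nu$ is $q$ times the geodesic curvature vector. So \eqref{curve} is a weighted curve shortening flow, and its static solutions are the geodesics of $\tilde g$. We start it from the ellipse
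\[
\gamma_0(\varsigma):=\Big(\frac45\sin\varsigma,\,-\frac52\cos\varsigma\Big),\qquad\varsigma\in\R/2\pi\Z,
\]
and denote its maximal existence time by $T$. The ellipse encloses the area $2\pi$. Hence $\oint\alpha_0=0$ along $\gamma_0$, and since $\alpha_0$ vanishes on the $\chi$-circles, the torus is monotone. It is embedded because $|\psi|\le\frac52<\pi$. The bound $|\psi|\le\frac52$ persists, by comparison with the static lines $\{\psi=\text{const}\}$.

By uniqueness, $\gamma_t$ remains symmetric under $h\mapsto-h$ and $\psi\mapsto-\psi$. On the quarter arc $\varsigma\in[0,\pi/2]$ we thus have $h=\beta=0$ at the left end, and $\psi=0$, $\beta=\pi/2$ at the right end. By \eqref{hbeta} and the strong maximum principle, $0<\beta<\pi/2$ in between. Consequently $\gamma_t$ is embedded, and the quarter arc is a graph
\[
\psi=-f(h,t),\qquad0\le h\le\bar h(t)<1,
\]
where $f(\cdot,t)$ is strictly decreasing and vanishes at $\bar h(t)$. The enclosed area $\mathcal A$ satisfies $\frac{d}{dt}\mathcal A=-\oint v\,dl=\mathcal A-2\pi$, so that
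\begin{equation}\label{area}
\int_0^{\bar h(t)}f(h,t)\,dh=\frac\pi2\qquad\text{for all }t\in[0,T).
\end{equation}
Because $\bar h<1$, there is a unique $h_*(t)\in(0,\bar h(t))$ with $f(h_*(t),t)=\pi/2$. The constraint \eqref{area} keeps this point away from the pole on bounded time intervals.

\begin{lemma}\label{lem:cross}
There is $\varepsilon>0$ such that $1-h_*(t)\ge\varepsilon e^{-5t}h_*(t)^3$ for all $t\in[0,T)$.
\end{lemma}

\begin{proof}
Let $\mathcal L:=\partial_t-\Delta+\frac{1+h^2}q\cos^2\beta$. On the quarter arc, \eqref{hbeta} gives $\mathcal L\sin\beta=(\beta')^2\sin\beta\ge0$ and
\[
\mathcal L(hq)=h(1-3h^2)+\big(3q+1+h^2\big)h\cos^2\beta\le5hq .
\]
Choose $\varepsilon_1\in(0,1]$ such that $\sin\beta\ge\varepsilon_1hq$ at $t=0$. The inequality
\[
\sin\beta\ge\varepsilon_1e^{-5t}hq
\]
holds at both ends of the arc for all $t$, and hence everywhere by the maximum principle. It follows that $-\partial_hf=2q^{-1}\tan\beta\ge2\varepsilon_1e^{-5t}h$, and so
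\[
f(h,t)\ge\frac\pi2+\varepsilon_1e^{-5t}(h_*^2-h^2)\qquad\text{for }0\le h\le h_* .
\]
Inserting this into \eqref{area} yields $\frac\pi2\ge\frac\pi2h_*+\frac23\varepsilon_1e^{-5t}h_*^3$.
\end{proof}

Minimal necks can now be used as barriers.

\begin{lemma}\label{lem:global}
We have $T=\infty$.
\end{lemma}

\begin{proof}
Suppose that $T<\infty$. By Lemma~\ref{lem:cross}, there is $h_0\in(\frac45,1)$ with $h_*(t)\le h_0$ for all $t<T$. Put $q_0:=1-h_0^2$. For $a\in(0,q_0)$, consider the geodesic of $\tilde g$ that is tangent to the line $\{h=\sqrt{1-a}\}$ at $\psi=0$. By the last identity in \eqref{hbeta}, it satisfies $q|\sin\beta|=a$. It therefore first reaches the height $h_0$ at
\[
|\psi|=\int_a^{q_0}\frac{a\,dq}{q\sqrt{q^2-a^2}\,\sqrt{1-q}}
\ge\arccos\frac a{q_0}+\frac a2\operatorname{arcosh}\frac{q_0}a ,
\]
where we used $(1-q)^{-1/2}\ge1+q/2$. Since $\arccos(a/q_0)=\frac\pi2-O(a)$, the right-hand side exceeds $\pi/2$ when $a$ is small. We fix such an $a$.

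The arc of this geodesic between the lines $\psi=\pm\pi/2$ lies in $\{h>h_0\}$, so it is disjoint from $\gamma_0$. Its endpoints never meet $\gamma_t$, because $\gamma_t$ meets these lines only at the heights $\pm h_*(t)$. The strong maximum principle excludes a first contact at an interior point. Hence $\bar h(t)<\sqrt{1-a}$ for all $t<T$, and the curves stay in a compact subset of $\Sigma$.

We may therefore regard \eqref{curve} as a flow on a closed Riemannian surface, with velocity equal to a smooth positive function of the position times the geodesic curvature vector. By the extension of Grayson's theorem due to Oaks \cite{Oaks}, an embedded closed curve under such a flow either exists for all time or shrinks to a point. The latter contradicts \eqref{area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
By Lemmas~\ref{lem:red} and~\ref{lem:global}, the flow of the embedded monotone torus over $\gamma_0$ is immortal. Let $\bar q(t):=1-\bar h(t)^2$. We integrate the last identity in \eqref{hbeta} over the quarter arc. Using $\cos\beta\,dl=\sqrt{2/q}\,dh$ and $d\mu_t=\sqrt{2q}\,dl\,d\chi$, we find
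\[
\bar q^{\,2}=\Big(\int qv\cos\beta\,dl\Big)^2
\le\int q^{3/2}\cos^2\beta\,dl\cdot\int v^2\sqrt q\,dl
\le\int_L|H|^2\,d\mu_t .
\]
Thus $\int_0^\infty\bar q^{\,2}\,dt\le V(0)$, and $\bar q(t_j)\to0$ along some sequence $t_j\to\infty$. At the right end of the quarter arc, the normal curvature of the $\chi$-circle has absolute value $\bar h/\sqrt{2\bar q}$. Hence $\|A(\cdot,t_j)\|_{L^\infty}\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} S.~N. Antontsev, J.~I. D\'iaz and S. Shmarev, \emph{Energy Methods for Free Boundary Problems}, Birkh\"auser, Boston, 2002.

\bibitem{CH} J. Chen and W. He, A note on singular time of mean curvature flow, \emph{Math. Z.} 266 (2010), 921--931.

\bibitem{CG} K. Cieliebak and E. Goldstein, A note on mean curvature, Maslov class and symplectic area of Lagrangian immersions, \emph{J. Symplectic Geom.} 2 (2004), 261--266.

\bibitem{Eva} C.~G. Evans, Lagrangian mean curvature flow in the complex projective plane, arXiv:2202.06859.

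\bibitem{FKW} N. Fujihara, T. Kajigaya and A. Wood, Convergence of cohomogeneity-one Lagrangian mean curvature flow in positive K\"ahler--Einstein manifolds, arXiv:2609.23627.

\bibitem{Gage} M.~E. Gage, Curve shortening on surfaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 23 (1990), 229--256.

\bibitem{Gray} M.~A. Grayson, Shortening embedded curves, \emph{Ann. of Math.} 129 (1989), 71--111.

\bibitem{HL} R. Harvey and H.~B. Lawson, Calibrated geometries, \emph{Acta Math.} 148 (1982), 47--157.

\bibitem{Hui} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, \emph{J. Differential Geom.} 31 (1990), 285--299.

\bibitem{Joy} D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, \emph{EMS Surv. Math. Sci.} 2 (2015), 1--62.

\bibitem{Kob} S. Kobayashi, On compact K\"ahler manifolds with positive definite Ricci tensor, \emph{Ann. of Math.} 74 (1961), 570--574.

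\bibitem{Li} H. Li, Convergence of Lagrangian mean curvature flow in K\"ahler--Einstein manifolds, \emph{Math. Z.} 271 (2012), 313--342.

\bibitem{MW} I. Medo\v{s} and M.-T. Wang, Deforming symplectomorphisms of complex projective spaces by the mean curvature flow, \emph{J. Differential Geom.} 87 (2011), 309--342.

\bibitem{MS} J.~H. Michael and L.~M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, \emph{Comm. Pure Appl. Math.} 26 (1973), 361--379.

\bibitem{Nev07} A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, \emph{Invent. Math.} 168 (2007), 449--484.

\bibitem{Nev13} A. Neves, Finite time singularities for Lagrangian mean curvature flow, \emph{Ann. of Math.} 177 (2013), 1029--1076.

\bibitem{Oaks} J.~A. Oaks, Singularities and self-intersections of curves evolving on surfaces, \emph{Indiana Univ. Math. J.} 43 (1994), 959--981.

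\bibitem{Pac} T. Pacini, Mean curvature flow, orbits, moment maps, \emph{Trans. Amer. Math. Soc.} 355 (2003), 3343--3357.

\bibitem{Sim} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, Canberra, 1983.

\bibitem{Smo} K. Smoczyk, A canonical way to deform a Lagrangian submanifold, arXiv:dg-ga/9605005.

\bibitem{Spo} L. Spolaor, Almgren's type regularity for semicalibrated currents, \emph{Adv. Math.} 350 (2019), 747--815.

\bibitem{STW} W.-B. Su, C.-J. Tsai and A. Wood, Infinite-time singularities of the Lagrangian mean curvature flow, arXiv:2401.02228.

\bibitem{TY} R.~P. Thomas and S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, \emph{Comm. Anal. Geom.} 10 (2002), 1075--1113.

\bibitem{Wang} M.-T. Wang, Deforming area preserving diffeomorphism of surfaces by mean curvature flow, \emph{Math. Res. Lett.} 8 (2001), 651--661.

\bibitem{Win} M. Winkler, Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system, \emph{J. Math. Pures Appl.} 100 (2013), 748--767.

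\end{thebibliography}

\end{document}
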